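\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
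\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The sharp threshold for gSQG with Kraichnan noise]{The sharp threshold for regularization by rough Kraichnan noise in the generalised SQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the generalised SQG equations on $\R^2$, with any parameter $\beta\in[0,2)$, driven by Kraichnan transport noise of any regularity $\alpha\in(0,1)$. Initial data lie in $L^1\cap L^p$ and forces are adapted processes in $L^1_t(L^1\cap L^p)$. For $1<p<\infty$ we prove that pathwise uniqueness, among solutions with $|\theta|^p$ uniformly integrable, holds if and only if $\alpha+\beta/2\le1-1/p$. In this range we obtain strong well-posedness with no further restriction on the parameters. We also treat small data at the endpoint $p=\infty$, $\alpha+\beta/2=1$, which includes SQG with $\alpha=1/2$. For all other parameters we construct a continuum of solutions with zero initial datum and the same force. The force is a fixed self-similar profile whose centre is carried by the noise. It can be taken deterministic if $\beta/2>1-1/p$ and $\beta\ne1$.
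\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries and main results}

This paper concerns the stochastic generalised Surface Quasi-Geostrophic (gSQG) equations on $[0,T]\times\R^2$,
\begin{equation}\label{eq:spde}
 \dd\theta+(K*\theta)\cdot\nabla\theta\dd t+\circ\dd W\cdot\nabla\theta=f\dd t,
 \qquad K*\theta=-\nabla^\perp|\nabla|^{\beta-2}\theta,\quad K(x)=c_\beta\frac{x^\perp}{|x|^{2+\beta}}.
\end{equation}
Here $T<\infty$ is arbitrary and $\beta\in[0,2)$; the values $\beta=0$ and $\beta=1$ give the Euler and SQG equations. The field $W$ is the incompressible Kraichnan noise of parameter $\alpha\in(0,1)$. It is Brownian in time, with spatial covariance
\begin{equation}\label{eq:Q}
 Q(z)=\frac1{2\pi}\int_{\R^2}\langle n\rangle^{-2-2\alpha}P^\perp_n e^{in\cdot z}\dd n,
 \qquad P_n^\perp=I-\frac{n\otimes n}{|n|^2}.
\end{equation}

Bagnara, Galeati and Maurelli \cite[Theorem 1.1]{BGM} proved that \eqref{eq:spde} is well-posed in $L^1\cap L^p$ when
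\begin{equation}\label{eq:threshold}
 \alpha+\frac\beta2\le1-\frac1p,
\end{equation}
under the further assumptions $0<\beta/2<\alpha<1/2$ and $2\le p<\infty$. Condition \eqref{eq:threshold} says that $L^p$ is critical or subcritical for the scaling of the equation. Later works \cite{BG,GLP} covered other parts of this region and raised two problems. Bagnara and Galeati \cite[Section 1.1]{BG} conjectured that, for $\beta\in(0,1)$, uniqueness extends to all $\alpha+\beta/2<1$. Galeati, Luongo and Pappalettera \cite[Section 1.1]{GLP} expect \eqref{eq:threshold} to be necessary as well, and note that no supercritical counterexample is known. We address both problems.

We call $(\theta_0,f)$ \emph{$L^p$ data} if $\theta_0\in L^1\cap L^p$ is deterministic and $f$ is progressively measurable with $\int_0^T\|f_t\|_{L^1\cap L^p}\dd t\in L^\infty(\Omega)$. An \emph{$L^p$ solution} is a solution (Definition \ref{def:sol}) whose paths are a.s.\ bounded in $L^1\cap L^p$. It is \emph{equi-integrable} if a.s.\ $\sup_t\|(|\theta_t|-R)_+\|_{p}\to0$ as $R\to\infty$. All solutions constructed below also satisfy, almost surely,
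\begin{equation}\label{eq:apriori}
 \|\theta_t\|_r\le\|\theta_0\|_r+\int_0^t\|f_s\|_r\dd s\qquad\forall\,t\in[0,T],\ r\in[1,p].
\end{equation}

\begin{theorem}\label{thm:WP}
Let $\alpha\in(0,1)$, $\beta\in[0,2)$ and $p\in(1,\infty]$ satisfy \eqref{eq:threshold}. Let $(\theta_0,f)$ be $L^p$ data on a given stochastic basis.
\begin{enumerate}
\item[(a)] If $\alpha+\beta/2<1$, then on this basis there is exactly one equi-integrable $L^p$ solution. If \eqref{eq:threshold} is strict, or if $\alpha-\beta/2\ge(2/p-1)_+$, it is the only $L^p$ solution.
\item[(b)] If $\alpha+\beta/2=1$, so that $p=\infty$, there is $\eps_*=\eps_*(\alpha)>0$ with the following property. If a.s.\ $\|\theta_0\|_\infty+\int_0^T\|f_t\|_\infty\dd t\le\eps_*$, then on this basis there is exactly one $L^\infty$ solution with $\sup_t\|\theta_t\|_\infty\le\eps_*$.
\end{enumerate}
If $\theta^j_0\to\theta_0$ in $L^1\cap L^p$ and $f^j\to f$ in $L^\infty_\omega L^1_t(L^1\cap L^p)$, with all data small in case {\rm(b)}, then $\sup_t|\langle\theta^j_t-\theta_t,\varphi\rangle|\to0$ in probability for every $\varphi\in C_c^\infty$.
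\end{theorem}

\begin{theorem}\label{thm:NU}
Let $\alpha\in(0,1)$, $\beta\in[0,2)$ and $p\in[1,\infty]$ satisfy $\alpha+\beta/2>1-1/p$. There exist $a>0$, $\bar F\in C_c^\infty(\R^2)$ and a continuous process $X$, which is an adapted functional of $W$, such that the following holds for
\begin{equation}\label{eq:force}
 f_t(x)=\ell(t)^{\beta-2a}\,\bar F\Big(\frac{x-X_t}{\ell(t)}\Big),\qquad \ell(t)=(at)^{1/a}.
\end{equation}
The pair $(0,f)$ is $L^p$ data. It admits a family $(\theta^c)_{c\in\R}$ of probabilistically weak, equi-integrable $L^p$ solutions for which the laws of $(\theta^c,W)$ are mutually singular. Any two of them can be realised on one stochastic basis with the same noise, and they then differ almost surely.

If $\beta\ne1$ and $\beta/2>1-1/p$, one can take $X\equiv0$, so that $f$ is deterministic.
\end{theorem}

\begin{corollary}
Let $\alpha\in(0,1)$, $\beta\in[0,2)$ and $p\in(1,\infty)$. Equi-integrable $L^p$ solutions are pathwise unique for all $L^p$ data if and only if \eqref{eq:threshold} holds.
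\end{corollary}

\begin{remark}
Theorem \ref{thm:WP} contains the existence and uniqueness statement of \cite[Theorem 1.1]{BGM}, and gives the range conjectured in \cite{BG} for data in $L^1\cap L^p$. To our knowledge the new cases include all $\beta\in(1,2)$ and, for the Kolmogorov value $\alpha=2/3$, all $\beta\in(1/3,2/3)$. For small data, part (b) settles the case $(\alpha,\beta,p)=(1/2,1,\infty)$ left open in \cite{BGM}.
\end{remark}

\begin{remark}
Three questions are not settled here. First, outside the range in the last sentence of Theorem \ref{thm:NU}, our force depends on the noise through $X$. We do not know whether a deterministic force, or no force, suffices there. Second, we do not treat large data in case (b). Third, when equality holds in \eqref{eq:threshold} and $\alpha-\beta/2<(2/p-1)_+$, we do not exclude solutions that fail to be equi-integrable.
\end{remark}

\subsection{Main ideas of the proof}

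\emph{Uniqueness.} As in \cite{CM,BGM}, we estimate the difference $\xi$ of two solutions in $H^{-s}$, where on average the noise gains $1-\alpha$ derivatives. This gain holds for all $0<s<2-\alpha$. We can therefore take $s$ so large that the gained norm is finite for every $L^p$ solution. We then symmetrise the nonlinear term in the two copies of $\xi$. Its symbol has one cancellation in each unbalanced frequency regime, and these are enough to close the estimate under \eqref{eq:threshold} alone.

\emph{Non-uniqueness.} If \eqref{eq:threshold} fails, there is $a$ with $2-2\alpha<a<\beta+2/p$. We use self-similar variables with length $\ell\sim t^{1/a}$ and time $\tau=\log\ell$, in a frame that moves with the noise. The upper bound on $a$ puts self-similar forces in $L^1_tL^p$. The lower bound makes the rescaled noise of size $e^{\nu\tau}$ as $\tau\to-\infty$, for some $\nu>0$. Following Vishik, we look for solutions that leave a profile $\bar\Theta$ along an unstable mode of size $e^{\lambda\tau}$. There are three points to deal with.
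\begin{itemize}
\item We need an unstable profile for every $\beta$. We place a strong vortex at a hyperbolic stagnation point of a much larger flow. The first moment of a perturbation does not feel the self-interaction of the vortex, so it grows with the external strain.
\item The noise also excites the unstable mode, and we need $\lambda$ to be small compared with $\nu$. We lower the amplitude of the profile until it is barely unstable.
\item The solutions are rough, so no derivative of the perturbation can be estimated. We use one $L^q$ estimate, in which transport drops out, together with a Volterra equation for finitely many smooth averages of the perturbation.
\end{itemize}

\subsection{Review of existing literature}

\emph{Regularization by Kraichnan noise.} Coghi and Maurelli \cite{CM} discovered the coercivity in negative Sobolev norms and applied it to the Euler equations; see also \cite{JL2}. It was extended to $\dot H^{-s}$, $s\in(0,1)$, in \cite{GGM}, and applied to gSQG in \cite{JL1,BGM}. For data in $L^p\cap\dot H^{-1}$, \cite{BG} covers \eqref{eq:threshold} when $\beta=0$, and when $\beta\in(0,1)$ with $\alpha+\beta\le1$. The paper \cite{GLP} covers $\beta\in\{0,1\}$ with $2\le p<\infty$. On the critical line with $\beta>0$, both papers impose a condition similar to our equi-integrability. For the torus, see \cite{LT}.

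\emph{Non-uniqueness through instability.} Self-similar instability as a route to non-uniqueness is due to Jia and \v Sver\'ak \cite{JS} and to Vishik \cite{Vis}; see also \cite{ABC,DM}. Unstable radial vortices for deterministic gSQG with $\beta\le1$ were built in \cite{CFMS} and used for the dissipative equations in \cite{MS}. The scheme was carried over to stochastically forced Navier--Stokes equations in \cite{HZZ}. For the deterministic Euler equations, non-uniqueness without a force has recently been announced in \cite{Coi}; see also \cite{Choi,HQSZ}. We use none of these results.

\emph{Borrowed ideas.} Splitting a critical solution into a small part and a bounded part comes from \cite{BGM}, as does the use of the Hamiltonian cancellation in Section \ref{sec:uniq}. Working just past the onset of instability, so that lower order errors can be absorbed, is an idea from \cite{JS}. Two-norm bootstrap arguments for instability go back at least to \cite{FSV}. The motion of a centre of vorticity in an external field is classical \cite{MP}. We also use the Delort--Schochet symmetrisation \cite{Sch}, Yudovich's limiting argument, and the inversion known in wave turbulence as the Zakharov transformation.

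\subsection{Structure of the paper}
Section \ref{sec:prelim} defines solutions and Section \ref{sec:exist} constructs them. Theorem \ref{thm:WP} is proved in Section \ref{sec:uniq} and Theorem \ref{thm:NU} in Section \ref{sec:NU}; these two sections are independent. Appendix \ref{app} contains auxiliary facts.

\subsection{Notation}
We write $\|\cdot\|_r$ for the norm of $L^r(\R^2)$, $r'$ for the conjugate exponent, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $x^\perp=(-x_2,x_1)$. The Fourier transform is unitary. For $N\in2^{\mathbb Z}$, $\xi_N$ is the homogeneous Littlewood--Paley block of $\xi$, with frequencies in $\{N/2\le|n|\le2N\}$. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\beta\ge1$, convolution with $K$ is a principal value. Filtrations satisfy the usual conditions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Structure of the noise}
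By \cite[Section 2.1]{BGM}, $W=\sum_k\sigma_kW^k$ with independent Brownian motions $W^k$ and smooth divergence-free fields $\sigma_k$. Moreover $\sum_k\sigma_k(x)\otimes\sigma_k(y)=Q(x-y)$ locally uniformly, and $Q(0)=2c_0I$.

Let $\sigma_k^\delta$ be the convolution of $\sigma_k$ with a radial, compactly supported mollifier at scale $\delta$. Then $\sum_k\sigma_k^\delta\otimes\sigma_k^\delta=2c_\delta I$, where $c_\delta\le c_0$ and $c_\delta\to c_0$. Taking the divergence gives $\sum_k\sigma_k^\delta\cdot\nabla\sigma_k^\delta=0$. From \eqref{eq:Q} we get $\sum_k|\sigma_k(x)-\sigma_k(x')|^2\lesssim|x-x'|^{2\alpha}$. By Minkowski's inequality,
\begin{equation}\label{eq:noise}
 \sum_k|\sigma_k^\delta(x)-\sigma_k^\ell(x')|^2\lesssim(|x-x'|+\delta+\ell)^{2\alpha},
 \qquad\sum_k|\nabla^j\sigma_k^\ell(x)|^2\lesssim_j\ell^{2\alpha-2j}\quad(j\ge1).
\end{equation}

\subsection{The nonlinearity and the notion of solution}
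Set $p_\beta=4/(4-\beta)$ and
\[
 \cN(\vartheta,\xi;\varphi)=\frac12\iint K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\vartheta(x)\xi(y)\dd x\dd y.
\]
Since $K$ is odd, $2\cN(\vartheta,\xi;\varphi)=\int(\xi\,K*\vartheta+\vartheta\,K*\xi)\cdot\nabla\varphi$ for regular functions. For $\delta\in(0,1)$ let $K^\delta(x)=[\chi(\delta|x|)-\chi(2|x|/\delta)]K(x)$. This kernel is smooth, compactly supported, odd and divergence free. We write $\cN^\delta$ for the corresponding form.

\begin{lemma}\label{lem:N}
Let $q\in(p_\beta,2]$, with $q<2$ if $\beta=0$. Then
\[
 |\cN(\vartheta,\xi;\varphi)|\le C\big(\|D^2\varphi\|_\infty+\|\nabla\varphi\|_{q'}\big)\|\vartheta\|_q\|\xi\|_q .
\]
The same bound holds for $\cN-\cN^\delta$, with a constant that tends to $0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
On $|x-y|<1$, use Young's inequality and $|x|^{-\beta}\mathbf 1_{|x|<1}\in L^{q'/2}$. On $|x-y|\ge1$, separate the two gradients and use H\"older's inequality with $K\mathbf 1_{|x|\ge1}\in L^{q'}$. The last claim follows by dominated convergence in these two norms.
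\end{proof}

\begin{definition}\label{def:sol}
A solution of \eqref{eq:spde} is an adapted process $\theta$ with the following properties. Its paths are a.s.\ continuous in the sense of distributions and bounded in $L^1\cap L^r$, for some $r>p_\beta$. For every $\varphi\in C_c^\infty$, a.s.\ for all $t$,
\begin{equation}\label{eq:weak}
\begin{split}
 \langle\theta_t,\varphi\rangle=\langle\theta_0,\varphi\rangle
 &+\int_0^t\big[\cN(\theta_s,\theta_s;\varphi)+c_0\langle\theta_s,\Delta\varphi\rangle+\langle f_s,\varphi\rangle\big]\dd s\\
 &+\sum_k\int_0^t\langle\theta_s,\sigma_k\cdot\nabla\varphi\rangle\dd W^k_s.
\end{split}
\end{equation}
\end{definition}

In the range of \cite{BGM}, \eqref{eq:weak} is the It\^o formulation used there. By density it extends to Schwartz test functions. Note that \eqref{eq:threshold} implies $p>p_\beta$.

\section{Weak existence}\label{sec:exist}

In this section $p\in(p_\beta,\infty]$ is arbitrary.

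\subsection{Regular approximations}

\begin{lemma}\label{lem:reg}
Let $\delta\in(0,1)$ and $t_0\in[0,T)$. Let $\theta_{t_0}$ be $\cF_{t_0}$-measurable and bounded in $L^1\cap L^p$, and let $f$ be as in the definition of $L^p$ data. There are an adapted process $\theta$ and a measure-preserving stochastic flow of diffeomorphisms $\Phi_t=\Phi_{t_0,t}$ such that
\begin{equation}\label{eq:lagr}
 \dd\Phi_t=(K^\delta*\theta_t)(\Phi_t)\dd t+\sum_k\sigma_k^\delta(\Phi_t)\dd W^k_t,
 \qquad\theta_t\circ\Phi_t=\theta_{t_0}+\int_{t_0}^tf_s\circ\Phi_s\dd s.
\end{equation}
Starting from time $t_0$, $\theta$ satisfies \eqref{eq:apriori}, and it satisfies \eqref{eq:weak} with $\cN^\delta,c_\delta,\sigma_k^\delta$. Moreover, for all $R>0$,
\begin{equation}\label{eq:UI}
 \|(|\theta_t|-R)_+\|_p\le\|(|\theta_{t_0}|-\tfrac R2)_+\|_p+\int_{t_0}^T\|(|f_s|-\tfrac R{2T})_+\|_p\dd s.
\end{equation}
\end{lemma}

\begin{proof}
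Let $u$ be a progressive divergence-free field with deterministic bounds on all its spatial derivatives. The SDE in \eqref{eq:lagr} with drift $u$ has the same It\^o and Stratonovich forms. It therefore generates a measure-preserving flow $\Phi_{s,t}$ \cite[Chapter 4]{Kun}. Define $\theta$ by the second formula in \eqref{eq:lagr}, and put
\[
 (\mathcal Tu)_t(x)=K^\delta*\theta_t(x)=\int K^\delta(x-\Phi_{t_0,t}(y))\theta_{t_0}(y)\dd y+\int_{t_0}^t\!\int K^\delta(x-\Phi_{s,t}(y))f_s(y)\dd y\dd s.
\]
The derivatives of $\mathcal Tu$ obey deterministic bounds independent of $u$. For two drifts with these bounds, Gr\"onwall's lemma gives
\[
 \E\big[|\Phi_{s,t}(y)-\Phi'_{s,t}(y)|^2\,\big|\,\cF_s\big]\lesssim\int_s^t\E\big[\|u_r-u_r'\|_\infty^2\,\big|\,\cF_s\big]\dd r.
\]
Since $f_s$ is $\cF_s$-measurable, Cauchy--Schwarz yields $\E\|(\mathcal Tu-\mathcal Tu')_t\|_\infty^2\lesssim\int_{t_0}^t\E\|u_r-u'_r\|^2_\infty\dd r$. Picard iteration now gives a fixed point. The weak formulation follows from It\^o's formula for $\varphi(\Phi_t)$, and the two bounds follow from \eqref{eq:lagr} and Minkowski's inequality.
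\end{proof}

\subsection{Passage to the limit}

Let $(\theta_0,f)$ be $L^p$ data. We call adapted, weakly continuous processes $\theta^j$ an \emph{approximating sequence} if there are $\delta_j\to0$, $t_j\to0$ and forces $f^j$ with the following two properties. On $[t_j,T]$, $\theta^j$ is given by Lemma \ref{lem:reg} with parameter $\delta_j$ and force $f^j$. Furthermore,
\[
 \sup_{t\le t_j}\|\theta^j_t-\theta_0\|_{L^1\cap L^p}+\int_0^T\|f^j_t-f_t\|_{L^1\cap L^p}\dd t\to0\quad\text{in }L^\infty(\Omega).
\]
Such processes take values in a fixed ball $\mathcal B$ of $L^1\cap L^p$. With the topology of distributions, $\mathcal B$ is compact and metrizable.

\begin{proposition}\label{prop:compact}
Let $(\theta^{1,j})_j$ and $(\theta^{2,j})_j$ be approximating sequences, and let $X$ be a continuous adapted process. Along a subsequence, $(\theta^{1,j},\theta^{2,j},W,f,X)$ converges in law to some $(\theta^1,\theta^2,W',f',X')$, the first two components in $C([0,T];\mathcal B)$. The limits $\theta^1,\theta^2$ are equi-integrable $L^p$ solutions on a common stochastic basis, with noise $W'$ and data $(\theta_0,f')$. They satisfy \eqref{eq:apriori} and \eqref{eq:UI} with $t_0=0$.
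\end{proposition}

\begin{proof}
Fix $\varphi\in C_c^\infty$. By Lemma \ref{lem:N}, the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, $\langle\theta^{i,j}_t,\varphi\rangle-\int_0^t\langle f^{i,j}_s,\varphi\rangle\dd s$ is bounded in $L^2(\Omega;C^{1/4}([t_j,T]))$. Using countably many $\varphi$ we obtain tightness.

Apply Skorokhod's theorem, regarding $f$ as an element of $L^1_{t,x}$. Independence of the increments of the noise from the past is preserved in the limit. Hence $W'$ is a noise for the filtration generated by $(\theta^1,\theta^2,W',\int_0^\cdot f',X')$.

For fixed $\delta$, the form $\cN^\delta(\cdot,\cdot\,;\varphi)$ has a $C_c^\infty$ kernel, so it is continuous on $\mathcal B\times\mathcal B$. By Lemma \ref{lem:N}, $\cN^\delta\to\cN$ uniformly there. Thus the nonlinear terms converge. The stochastic integrands converge boundedly in $\ell^2$, since $\sum_k|\sigma_k|^2$ converges locally uniformly. The stochastic integrals then converge in probability \cite[Lemma 2.1]{DGT}. This proves \eqref{eq:weak}.

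The left sides of \eqref{eq:apriori} and \eqref{eq:UI} are lower semicontinuous on $\mathcal B$. Up to $o(1)$, the right sides are Borel functions of the copies of $f$. These copies converge a.s.\ and have the same law, so by Lusin's theorem the right sides converge in probability. Both bounds therefore pass to the limit. Finally, \eqref{eq:UI} gives equi-integrability for $p<\infty$ by dominated convergence, and for $p=\infty$ it is automatic.
\end{proof}

\section{Uniqueness and stability}\label{sec:uniq}

Assume \eqref{eq:threshold}, and define $p_*\in(1,p]$ by $1/p_*=1-\alpha-\beta/2$.

\begin{theorem}\label{thm:uniq}
There is $\eps_*=\eps_*(\alpha,\beta)>0$ such that two $L^{p_*}$ solutions $\theta^1,\theta^2$ with the same basis, noise and data coincide in each of the following cases:
\begin{enumerate}
\item[(i)] $p_*<\infty$ and both are equi-integrable;
\item[(ii)] $p_*=\infty$ and $\sup_t\|\theta^i_t\|_\infty\le\eps_*$ for $i=1,2$;
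\item[(iii)] $p_*<\infty$, $\alpha-\beta/2\ge(2/p_*-1)_+$, and $\theta^1$ is equi-integrable.
\end{enumerate}
\end{theorem}

We first deduce the well-posedness result.

\begin{proof}[Proof of Theorem \ref{thm:WP}]
If $p>p_*$, every $L^p$ solution is an equi-integrable $L^{p_*}$ solution. Take an approximating sequence from Lemma \ref{lem:reg}. By Proposition \ref{prop:compact} and cases (i) and (ii), any two subsequences have a joint limit law supported on the diagonal. By the Gy\"ongy--Krylov criterion \cite[Lemma 1.1]{GK}, the sequence converges in probability in $C([0,T];\mathcal B)$. The same passage to the limit shows that its limit is a solution on the original basis, satisfying \eqref{eq:apriori} and \eqref{eq:UI}. The uniqueness claims now follow from Theorem \ref{thm:uniq}.

The proof of Proposition \ref{prop:compact} uses only the weak formulation and these two bounds. It therefore applies to the solutions with data $(\theta_0^j,f^j)$, and the same argument gives their convergence.
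\end{proof}

\subsection{Preparations}

Let $0<s<2-\alpha$ and $\gamma=s-1+\alpha$. Fix a smooth radial $m>0$ with $m(n)=|n|^{-2s}$ for $|n|\ge1$. Set $m_R(n)=m(n)\chi(|n|/R)^2$ for $R\in[1,\infty]$, so that $m_\infty=m$. Uniformly in $R$ we have $|\nabla^jm_R(n)|\lesssim_j\langle n\rangle^{-2s-j}$. Define
\[
 F_R(n)=\frac1{2\pi}\int\langle n'-n\rangle^{-2-2\alpha}|P^\perp_{n'-n}n|^2\big(m_R(n')-m_R(n)\big)\dd n'.
\]
For homogeneous weights with $s\le1$, the next lemma is in \cite{CM,GGM}.

\begin{lemma}\label{lem:coercive}
We have $|F_R(n)|\lesssim\langle n\rangle^{-2\gamma}$ uniformly in $R$, and $F_R\to F_\infty$ pointwise. Moreover, for some $\kappa_0>0$,
\[
 F_\infty(n)\le-\kappa_0\langle n\rangle^{-2\gamma}+C\langle n\rangle^{-2s}.
\]
\end{lemma}

\begin{proof}
The pointwise convergence and the bound for $|n|\le2$ are clear. Let $|n|>2$ and $h=n'-n$. On $|h|\le|n|/2$, symmetrise under $h\mapsto-h$. The integrand becomes $O(|h|^{-2\alpha}|n|^{-2s})$. On $|h|>|n|/2$, use $|P_h^\perp n|=|P_h^\perp n'|\le|n|\wedge|n'|$. The integrand there is at most a constant times
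\[
 |h|^{-2-2\alpha}(|n|\wedge|n'|)^2\big(|n'|^{-2s}+|n|^{-2s}\big).
\]
Since $s<2$, both majorants have integral $C|n|^{-2\gamma}$.

Let $e$ be a unit vector. After rescaling, the same majorants and dominated convergence give
\[
 \lim_{\rho\to\infty}2\pi\rho^{2\gamma}F_\infty(\rho e)=J:=\mathrm{p.v.}\!\int j(n)\big(|n|^{-2s}-1\big)\dd n,
 \qquad j(n)=\frac{(e^\perp\cdot n)^2}{|n-e|^{4+2\alpha}}.
\]
To compute the principal value we may remove $\{|n-e|^2<\eps^2|n|\}$ in place of the disc of radius $\eps$. Indeed, the two sets differ by a set of area $O(\eps^3)$, on which the integrand is $O(\eps^{-1-2\alpha})$. The new set is invariant under the inversion $n\mapsto n/|n|^2$, which transforms $j(n)\dd n$ into $j(n)|n|^{2\alpha-4}\dd n$. Applying the inversion to the region $|n|>1$, we find
\[
 J=\int_{|n|<1}j(n)\big(|n|^{-2s}-1\big)\big(1-|n|^{2s+2\alpha-4}\big)\dd n.
\]
This is negative because $0<s<2-\alpha$, and the last claim follows.
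\end{proof}

Next, set
\[
 T_R(\vartheta,\xi,\xi')=\cN(\vartheta,\xi;m_R(D)\xi')+\cN(\vartheta,\xi';m_R(D)\xi),
 \qquad[\xi]=\sum_{M\le1}\|\xi_M\|_2 .
\]

\begin{lemma}\label{lem:tri}
Let $r\in(1,\infty]$ with $\beta+2/r>0$. Put $\varrho=\min(1/r,1/r')$ and $\gamma_r=s-\beta/2-1/r$, and assume
\begin{equation}\label{eq:s}
 \eps_1:=s-1+\frac\beta2+\varrho>0,\qquad\eps_2:=2-\frac\beta2-s+\varrho>0.
\end{equation}
Then, uniformly in $R\in[1,\infty]$,
\begin{equation}\label{eq:tri}
 \sum_{N_1,N_2,N_3}|T_R(\vartheta_{N_1},\xi_{N_2},\xi_{N_3})|
 \lesssim\|\vartheta\|_r\|\xi\|_{H^{-\gamma_r}}^2+\|\vartheta\|_{L^1\cap L^r}[\xi]\,\|\xi\|_{H^{-\gamma_r}}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Gamma_i=|n_i|^{\beta-2}$ and $m_i=m_R(n_i)$. Up to a constant, the symbol of $T_R$ on $\{n_1+n_2+n_3=0\}$ is
\begin{align}
 \mathfrak t&=(n_1^\perp\cdot n_2)\big[(\Gamma_2-\Gamma_1)m_3-(\Gamma_3-\Gamma_1)m_2\big]\label{eq:t1}\\
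 &=(n_1^\perp\cdot n_2)\big[(\Gamma_1-\Gamma_3)(m_2-m_3)+(\Gamma_2-\Gamma_3)m_3\big].\label{eq:t2}
\end{align}
By symmetry assume $N_2\le N_3=:N$. Put $a_N=\langle N\rangle^{-\gamma_r}\|\xi_N\|_2$.

In each case below we use as variables $n_3$ and a frequency of size $M\lesssim N$. When $M\ll N$, the two high frequencies are nearly opposite. We then write the difference of the even function $\Gamma$ or $m_R$ at these frequencies as the integral of its gradient along a segment. This shows that the stated bounds on $\mathfrak t$ persist under differentiation, with a factor $M^{-1}$ or $N^{-1}$ for each derivative in the respective variable. By Lemma \ref{lem:mult} we may then apply H\"older's inequality.

\emph{Case I: $N_2\ge N/16$.} Here $M:=N_1\le8N$, and \eqref{eq:t2} gives $|\mathfrak t|\lesssim M^\beta\langle N\rangle^{-2s}$. Since $\|\vartheta_M\|_\infty\lesssim M^{2/r}\|\vartheta\|_r$, the sum over $M$ is at most a constant times
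\[
 N^{\beta+2/r}\langle N\rangle^{-2s}\|\vartheta\|_r\|\xi_{N_2}\|_2\|\xi_N\|_2\lesssim\|\vartheta\|_r\,a_{N_2}a_N.
\]
These terms sum to at most the first term in \eqref{eq:tri}.

\emph{Case II: $M:=N_2<N/16$.} Here $N_1\sim N$, and \eqref{eq:t1} gives
\[
 |\mathfrak t|\lesssim M^{\beta-1}N\langle N\rangle^{-2s}+M^2N^{\beta-2}\langle M\rangle^{-2s}.
\]
Suppose first that $M>1$. Place $\vartheta_{N_1}$ in $L^r$. Place $(\xi_M,\xi_N)$ in $L^{2r/(r-2)}\times L^2$ if $r\ge2$, and in $L^\infty\times L^{r'}$ if $r<2$. By Bernstein's inequality, the product of the three norms is at most a constant times $M^{1/r+\varrho}N^{1/r-\varrho}\|\vartheta\|_r\|\xi_M\|_2\|\xi_N\|_2$. The term is therefore bounded by
\[
 C\big[(M/N)^{\eps_1}+(M/N)^{\eps_2}\big]\|\vartheta\|_r\,a_Ma_N,
\]
and Schur's test again gives the first term in \eqref{eq:tri}.

Suppose now that $M\le1$. We use $\|\xi_M\|_\infty\lesssim M\|\xi_M\|_2$ and
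\[
 \|\vartheta_{N_1}\|_{r\wedge2}\|\xi_N\|_{(r\wedge2)'}\lesssim N^{1/r-\varrho}\|\vartheta\|_{L^1\cap L^r}\|\xi_N\|_2 .
\]
The term is then bounded by $C\min(N,N^{-\eps_1}+N^{-\eps_2})\|\vartheta\|_{L^1\cap L^r}\|\xi_M\|_2\,a_N$. Summing gives the second term in \eqref{eq:tri}.
\end{proof}

For $R<\infty$, Lemma \ref{lem:N} shows that $T_R$ is continuous on $(L^q)^3$. Hence $T_R(\vartheta,\xi,\xi)$ is the sum of its dyadic series. We define $T_\infty(\vartheta,\xi,\xi)$ by that series. The termwise bounds above are uniform in $R$, so $T_R\to T_\infty$ whenever the right side of \eqref{eq:tri} is finite.

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
In cases (i) and (ii) take $s=\max(1,2/p_*-\alpha)=\max(1,2-3\alpha-\beta)$. In case (iii) take $s=1-\beta/2$. In each case $0<s<2-\alpha$, and the hypotheses of Lemma \ref{lem:tri} hold for the exponent $p_*$, with $\gamma_{p_*}=\gamma$. Also $\gamma\ge(2/p_*-1)_+$, so that
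\begin{equation}\label{eq:embed}
 L^1\cap L^{p_*}\hookrightarrow H^{-\gamma}.
\end{equation}
If $p_*<\infty$, fix $r>p_*$ so close to $p_*$ that \eqref{eq:s} still holds. Then $\gamma<\gamma_r\le s$.

Put $\xi=\theta^1-\theta^2$ and $\vartheta=(\theta^1+\theta^2)/2$. For $A>0$, let $\zeta$ be the minimum of $T$ and the first time at which $\|\theta^i_t\|_{L^1\cap L^{p_*}}>A$ or $\|(|\theta^i_t|-A)_+\|_{p_*}>\eps_*$ for some $i$. In case (iii), the second condition is imposed only on $\theta^1$. Almost surely $\zeta=T$ for all large $A$, so it suffices to prove that $\xi_{\cdot\wedge\zeta}=0$.

\emph{Step 1: the balance.} The difference of the nonlinear terms is $2\cN(\vartheta,\xi;\varphi)$. For $R<\infty$, the value $\sqrt{m_R}(D)\xi(x)$ is the pairing of $\xi$ with a Schwartz function. Apply It\^o's formula to its square and integrate in $x$. By \eqref{eq:Q},
\begin{align*}
 \sum_k\big|\widehat{\sigma_k\cdot\nabla\xi}(n')\big|^2&=\frac1{2\pi}\int\langle n'-n\rangle^{-2-2\alpha}|P^\perp_{n'-n}n|^2|\hat\xi(n)|^2\dd n,\\
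 2c_0|n|^2&=\frac1{2\pi}\int\langle n'-n\rangle^{-2-2\alpha}|P^\perp_{n'-n}n|^2\dd n'.
\end{align*}
So the quadratic variation and the Laplacian together contribute $\int F_R|\hat\xi|^2$. Take expectations and let $R\to\infty$, which is justified by \eqref{eq:embed} and Lemmas \ref{lem:coercive} and \ref{lem:tri}. The function $y(t)=\E\int m|\hat\xi_{t\wedge\zeta}|^2$ is then Lipschitz, $y(0)=0$, and
\begin{equation}\label{eq:balance}
 y'(t)\le\E\Big[\mathbf 1_{t<\zeta}\big(2T_\infty(\vartheta_t,\xi_t,\xi_t)-\kappa_0\|\xi_t\|_{H^{-\gamma}}^2+C\|\xi_t\|^2_{H^{-s}}\big)\Big].
\end{equation}

\emph{Step 2: the nonlinear term.} We claim that for $t<\zeta$,
\begin{equation}\label{eq:claim}
 2|T_\infty(\vartheta,\xi,\xi)|\le C_0\eps_*\|\xi\|^2_{H^{-\gamma}}+C_A\big(\|\xi\|^2_{H^{-\gamma_r}}+[\xi]\,\|\xi\|_{H^{-\gamma}}\big),
\end{equation}
where $C_0$ depends only on $\alpha$ and $\beta$. In case (ii) this is Lemma \ref{lem:tri}, and the term with $\gamma_r$ is absent. In case (i), truncate each $\theta^i$ at the levels $\pm A$. Apply Lemma \ref{lem:tri} with exponent $r$ to the truncations, and with exponent $p_*$ to the remainders.

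In case (iii), write $\vartheta=\theta^1-\xi/2$. The term with $\theta^1$ is handled as before, so it remains to bound $T_\infty(\xi,\xi,\xi)$. If all $N_i\ge2$, then $m_i=\Gamma_i$ and $\mathfrak t=(n_1^\perp\cdot n_2)\Gamma_1(\Gamma_2-\Gamma_3)$. The sum of this symbol over cyclic permutations vanishes, so these dyadic terms add up to zero. Among the other terms, those with $N_1\le128$ are bounded by Lemma \ref{lem:tri} with exponent $r$, since the low-frequency part of $\xi$ is bounded in $L^1\cap L^\infty$. Those with $N_1>128$ belong to Case II with $M\le1$, and contribute at most $C_A[\xi]\|\xi\|_{H^{-\gamma}}$. This proves \eqref{eq:claim}.

\emph{Step 3: conclusion.} Choose $\eps_*=\kappa_0/(2C_0)$. For every integer $L\ge1$, the Cauchy--Schwarz and Bernstein inequalities give $[\xi]\lesssim\sqrt L\|\xi\|_{H^{-s}}+2^{-L}\|\xi\|_1$. Interpolate $H^{-\gamma_r}$ between $H^{-\gamma}$ and $H^{-s}$, and use Young's inequality in \eqref{eq:balance} and \eqref{eq:claim}. We obtain $y'\le C(Ly+4^{-L})$, with $C$ independent of $L$. Hence $y(t)\le4^{-L}e^{CLt}$. Letting $L\to\infty$ gives $y=0$ on $[0,1/C]$, and iteration covers $[0,T]$.
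\end{proof}

\section{Non-uniqueness in the supercritical regime}\label{sec:NU}

Assume now that $\beta+2/p>2-2\alpha$. If $\beta\ge1$, set $q=2$. If $\beta<1$, choose $q\in(p_\beta,2)$ so close to $p_\beta$ that $\beta+2/q>2-2\alpha$; this is possible because $\beta+2/p_\beta=2+\beta/2$. Replacing $p$ by $\max(p,q)$ preserves the assumption and strengthens the conclusion, so we take $p\ge q$. Fix $a$ with
\[
 2-2\alpha<a<\beta+\frac2p,\qquad\text{and set}\qquad
 \nu=\frac a2-1+\alpha>0,\qquad\kappa=\frac12\Big(\beta+\frac2q-a\Big)>0.
\]
If $\beta\ne1$ and $\beta+2/p>2$, we can choose $q$ and $a$ so that $a>2$. We call this the \emph{deterministic case}, and there we set $\nu=a/2-1$ instead.

Let $\ell=(at)^{1/a}$ and $\tau=\log\ell$, so that $\dd t=\ell^a\dd\tau$. We use the variables
\begin{equation}\label{eq:ss}
 \Theta(\tau,y)=\ell^{a-\beta}\theta_t(X_t+\ell y),\qquad F(\tau,y)=\ell^{2a-\beta}f_t(X_t+\ell y).
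\end{equation}
Without noise, and with $X=0$, the equation becomes
\begin{equation}\label{eq:sseq}
 \partial_\tau\Theta=(a-\beta)\Theta-(K*\Theta-y)\cdot\nabla\Theta+F.
\end{equation}

\subsection{The linearised problem}

For $\Theta\in C_c^\infty$ let $C_\Theta w=-\nabla\Theta\cdot(K*w)$. The linearisation of \eqref{eq:sseq} at $\Theta$ acts on test functions by
\[
 \cL_\Theta^*g=(a-\beta-2)g+(K*\Theta-y)\cdot\nabla g+C_\Theta^*g,\qquad C^*_\Theta g=\sum_{i=1}^2K_i*(g\,\partial_i\Theta).
\]
Since $K$ is divergence free,
\begin{equation}\label{eq:lin}
 2\cN(\Theta,w;g)=\langle w,(K*\Theta)\cdot\nabla g+C_\Theta^*g\rangle.
\end{equation}
If $\beta<1$, put $B_\Theta=C_\Theta$. If $\beta\ge1$, let $B_\Theta$ be the symmetric part of $C_\Theta$, which has kernel $-\frac12K(x-y)\cdot(\nabla\Theta(x)-\nabla\Theta(y))$. Since $q=2$ in the second case, only $B_\Theta$ contributes to $L^q$ and $L^{q'}$ energy estimates. Define $C^\delta_\Theta$ and $B_\Theta^\delta$ in the same way from $K^\delta$.

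\begin{lemma}\label{lem:B}
In the operator norm of $L^q$, $B^\delta_\Theta\to B_\Theta$. Moreover, $B_\Theta$ is a norm limit of operators
\begin{equation}\label{eq:Pi}
 \Pi w=\sum_{j=1}^J\langle w,g_j\rangle h_j,\qquad g_j,h_j\in C_c^\infty(\R^2;\R).
\end{equation}
\end{lemma}

\begin{proof}
Near the diagonal, the kernel of $B_\Theta$ is $O(|x-y|^{-1-\beta})$ if $\beta<1$ and $O(|x-y|^{-\beta})$ if $\beta\ge1$. Both majorants are locally integrable, so Young's inequality handles the region $|x-y|<\delta$. On $|x-y|>1/\delta$ we use H\"older's inequality, $K\mathbf 1_{|x|\ge1}\in L^{q'}$ and $\nabla\Theta\in L^q$; if $q=2$ the same bound holds for the adjoint. Finally, $B_\Theta^\delta$ has a $C_c^\infty$ kernel. Such a kernel is a uniform limit of sums of smooth tensor products supported in a fixed compact set.
\end{proof}

We call $(\Theta,\Pi)$ a \emph{pair} if $\Pi$ has the form \eqref{eq:Pi} and $\|B_\Theta-\Pi\|_{L^q\to L^q}\le\kappa$. Let $\cG\subset L^{q'}$ be the space of smooth functions for which all the norms
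\[
 |g|_j=\max_{i\le j}\sup_y\langle y\rangle^{1+\beta+i}|\nabla^ig(y)|
\]
are finite. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:S}
Let $(\Theta,\Pi)$ be a pair and $\cA=\cL_\Theta^*-\Pi^*$. For each initial value $g\in\cG$, the equation $\partial_sg=\cA g$ has a unique solution $S(s)g$ that is locally bounded in $\cG$. It satisfies
\[
 \|S(s)g\|_{q'}\le e^{-\kappa s}\|g\|_{q'},\qquad|S(s)g|_j\le C_je^{C_js}|g|_{j+3}.
\]
\end{lemma}

To a pair we attach a $J\times J$ matrix kernel, its Laplace transform and a determinant:
\[
 \sM_{ij}(s)=\langle h_j,S(s)g_i\rangle,\qquad\widehat\sM(z)=\int_0^\infty e^{-zs}\sM(s)\dd s,\qquad\cD(z)=\det\big(I-\widehat\sM(z)\big).
\]
The function $\cD$ is holomorphic in $\operatorname{Re}z>-\kappa$, because
\begin{equation}\label{eq:M}
 |\sM_{ij}(s)|\le\|h_j\|_q\|g_i\|_{q'}\,e^{-\kappa s}.
\end{equation}

\subsection{A weakly unstable profile}

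\begin{proposition}\label{prop:unstable}
For every sufficiently small $\lambda>0$ there is a pair whose determinant has a zero on $\operatorname{Re}z=\lambda$ and none in $\operatorname{Re}z>\lambda$.
\end{proposition}

\begin{proof}
Write $K=-\nabla^\perp G$, where $G$ is a positive multiple of $|x|^{-\beta}$, or of $-\log|x|$ if $\beta=0$. Put $c_*=4+\beta-a$.

\emph{Step 1: a vortex in a strain.} Let $\Theta^{\rm out}=\phi(|y|)y_1y_2$, with $0\le\phi\in C_c^\infty(0,\infty)$ and $\phi\not\equiv0$. The function $G*\Theta^{\rm out}$ is odd in each coordinate. Its mixed derivative at $0$ is positive, since $\partial_1\partial_2G$ is a positive multiple of $y_1y_2|y|^{-4-\beta}$. Normalise $\phi$ so that this derivative equals $c_*$. As $D\to\infty$, the velocity generated by $D^\beta\Theta^{\rm out}(\cdot/D)$ satisfies
\[
 D\,(K*\Theta^{\rm out})(y/D)\to c_*(y_1,-y_2)\quad\text{locally uniformly}.
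\]

Let $\Theta^{\rm in}$ be a large multiple of a nonzero, nonnegative radial function in $C_c^\infty(\{|y|<1\})$. Set
\[
 \psi=G*\Theta^{\rm in}+c_*y_1y_2,\qquad b=-\nabla^\perp\psi-y=K*\Theta^{\rm in}+c_*(y_1,-y_2)-y.
\]
The radial function $G*\Theta^{\rm in}$ has negative radial derivative for $|y|>1$. If the multiple is large enough, then $b\cdot\nabla\psi=-y\cdot\nabla\psi>0$ on $\{2\le|y|\le3\}$, and there is a number $\psi_0$ with $\max_{|y|=3}\psi<\psi_0<\min_{|y|=2}\psi$. The compact set
\[
 \cO=\{|y|\le2\}\cup\{2\le|y|\le3,\ \psi\ge\psi_0\}
\]
is therefore forward invariant under the flow $\Psi_s$ of $b$.

\emph{Step 2: instability.} Let $\Theta_D=\Theta^{\rm in}+D^\beta\Theta^{\rm out}(\cdot/D)$. Choose $\Pi^{\rm in}$ and $\Pi^{\rm out}$ of the form \eqref{eq:Pi} within $\kappa/2$ of $B_{\Theta^{\rm in}}$ and $B_{\Theta^{\rm out}}$. The operator $B$ of the dilated outer profile is the conjugate of $B_{\Theta^{\rm out}}$ by the $L^q$ isometry $w\mapsto D^{-2/q}w(\cdot/D)$. Conjugating $\Pi^{\rm out}$ in the same way and adding $\Pi^{\rm in}$, we obtain pairs $(\Theta_D,\Pi_D)$. For these pairs, $J$, $\|g_j\|_{q'}$ and $\|h_j\|_q$ do not depend on $D$.

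We claim that one of the determinants $\cD_D$ has a zero in $\operatorname{Re}z>0$. Suppose not. By \eqref{eq:M}, the $\cD_D$ are uniformly bounded there, and tend to $1$ as $\operatorname{Re}z\to\infty$ uniformly in $D$. By the theorems of Montel and Hurwitz, they converge along some sequence $D\to\infty$ to a function without zeros. Along this sequence the matrices $(I-\widehat\sM_D(1))^{-1}$ are bounded.

Define $\cR_D$ on $L^q$ by $\langle\cR_Dh,g\rangle=\int_0^\infty e^{-s}\langle h,S_D(s)g\rangle\dd s$. Then $\|\cR_D\|\le1$ and $\langle\cR_Dh,g-\cA_Dg\rangle=\langle h,g\rangle$ for $g\in\cG$. Fix $h\in C_c^\infty(\{|y|<1\})$ with $\int y_1h\ne0$, and set
\[
 x=(I-\widehat\sM_D(1))^{-1}\big(\langle\cR_Dh,g_i\rangle\big)_i,\qquad w_D=\cR_D\Big(h+\sum_jx_jh_j\Big).
\]
Then $\langle w_D,g_i\rangle=x_i$, and so $\langle w_D,g-\cL^*_{\Theta_D}g\rangle=\langle h,g\rangle$. The $w_D$ are bounded in $L^q$; let $w$ be a weak limit point. On any compact set the dilated outer profile vanishes for large $D$. Hence
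\begin{equation}\label{eq:limit}
 \big\langle w,\,(3+\beta-a)g-b\cdot\nabla g-C^*_{\Theta^{\rm in}}g\big\rangle=\langle h,g\rangle\qquad\forall\,g\in C_c^\infty.
\end{equation}

Let $g\in C_c^\infty(\R^2\setminus\cO)$. By invariance, $g\circ\Psi_s\in C_c^\infty(\R^2\setminus\cO)$ for $s\ge0$. Testing \eqref{eq:limit} with these functions gives $\langle w,g\circ\Psi_s\rangle=e^{(3+\beta-a)s}\langle w,g\rangle$. On the other hand, $\operatorname{div}b=-2$ gives $\|g\circ\Psi_s\|_{q'}=e^{2s/q'}\|g\|_{q'}$. Since $3+\beta-a-2/q'=1+2\kappa>0$, we conclude that $\langle w,g\rangle=0$. Thus $w$ is supported in $\cO$.

Now take $g$ equal to $y_1$ near $\cO$. Since $K$ is divergence free, $C^*_{\Theta^{\rm in}}g=-K_1*\Theta^{\rm in}$. On $\cO$ we also have $b\cdot\nabla g=K_1*\Theta^{\rm in}+(c_*-1)y_1$. By the choice of $c_*$, the left side of \eqref{eq:limit} vanishes. The right side does not, which proves the claim.

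\emph{Step 3: tuning.} Fix a pair $(\Theta,\Pi)$ given by the claim. For $\mu\in[0,1]$ consider the pair $(\mu\Theta,\mu\Pi)$, with $h_j$ replaced by $\mu h_j$. Duhamel's formula and Lemma \ref{lem:S} give
\[
 \|S_{\mu'}(s)g-S_\mu(s)g\|_{q'}\le\int_0^s\|(\cA_{\mu'}-\cA_\mu)S_\mu(r)g\|_{q'}\dd r\to0\quad\text{as }\mu'\to\mu.
\]
Together with \eqref{eq:M}, this shows that $\mu\mapsto\sM_\mu\in L^1(0,\infty)$ is continuous. By the Riemann--Lebesgue lemma, applied to this compact family, the zeros of all $\cD_\mu$ in $\operatorname{Re}z\ge0$ lie in one compact set. Hence
\[
 \lambda(\mu)=\max\big(\{0\}\cup\{\operatorname{Re}z:\cD_\mu(z)=0\}\big)
\]
is upper semicontinuous. It is lower semicontinuous by Hurwitz's theorem. Since $\lambda(0)=0<\lambda(1)$, it takes every value in between.
\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem \ref{thm:NU}]
The property that will distinguish the solutions depends only on their behaviour as $t\to0$. We may therefore assume $T\ge1/a$, so that the time interval contains $\tau=0$.

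Take a pair $(\bar\Theta,\Pi)$ from Proposition \ref{prop:unstable} with
\begin{equation}\label{eq:lambda}
 0<\lambda\le(q-1)\nu/4.
\end{equation}
Choose $z_*$ and $v\in\mathbb C^J$ with $\operatorname{Re}z_*=\lambda$, $\widehat\sM(z_*)v=v$ and $\operatorname{Re}v\ne0$. The function $Y_*(\tau)=\operatorname{Re}(e^{z_*\tau}v)$ satisfies
\begin{equation}\label{eq:Ystar}
 Y_*(\tau)=\int_{-\infty}^\tau\sM(\tau-s)Y_*(s)\dd s.
\end{equation}
Fix $b_0\ge\kappa$ such that $|S(s)g_i|_2\le Ce^{b_0s}$ for all $i$, and put $\eps=\kappa\lambda/(4b_0)\le\lambda/4$.

\emph{Step 1: the force.} Let $\bar F=(\beta-a)\bar\Theta+(K*\bar\Theta-y)\cdot\nabla\bar\Theta\in C_c^\infty$, so that $\bar\Theta$ is a steady state of \eqref{eq:sseq}. In the deterministic case let $X=0$. Otherwise let $X$ solve
\[
 X_t=\sum_k\int_0^t\sigma_k^{\ell(s)}(X_s)\dd W^k_s.
\]
The coefficients are bounded in $\ell^2$. By \eqref{eq:noise}, their squared Lipschitz constant is $O(s^{-(2-2\alpha)/a})$, which is integrable. So this equation has a unique strong solution. Define $f$ by \eqref{eq:force}. For $r\le p$ we have $\int_0^t\|f_s\|_r\dd s=C_r\ell(t)^{\beta+2/r-a}$, so $(0,f)$ is $L^p$ data.

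For a process $\theta$, define $\Theta$ by \eqref{eq:ss}, and set
\[
 w=\Theta-\bar\Theta,\qquad Y(\tau)=\big(\langle w(\tau),g_i\rangle\big)_{i\le J}.
\]
For each $c\in\R$ we will construct a solution such that
\begin{equation}\label{eq:goal}
 \int_{-\infty}^0e^{-(\lambda+\eps)\tau}|Y(\tau)-cY_*(\tau)|\dd\tau<\infty\qquad\text{a.s.}
\end{equation}

\emph{Step 2: approximations.} Fix $c$. Let $\tau_0<0$ correspond to the time $t_0$. Below, constants may depend on $c$ and on the objects fixed above, but not on $\tau_0$. For $\tau\ge\tau_0$ set
\[
 V(\tau)=c\int_{-\infty}^{\tau_0}\sM(\tau-s)Y_*(s)\dd s,\qquad\text{so that}\quad|V(\tau)|\le Ce^{\lambda\tau_0}.
\]
For $t\le t_0$, define $\theta_t$ by $\Theta=\bar\Theta$. For $t\ge t_0$, let $\theta$ be given by Lemma \ref{lem:reg}, with the force corresponding to $F=\bar F+\sum_jV_jh_j$ and with a parameter $\delta\le e^{\tau_0}$ chosen below. As $\tau_0\to-\infty$, these processes form an approximating sequence for the data $(0,f)$. By \eqref{eq:apriori},
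\begin{equation}\label{eq:bdd}
 \|\Theta(\tau)\|_{L^1\cap L^p}\le C.
\end{equation}

In the variables \eqref{eq:ss}, $K^\delta$ becomes the truncated kernel $\tilde K(y)=\ell^{1+\beta}K^\delta(\ell y)$. We mark the associated objects with a tilde. By the proofs of Lemmas \ref{lem:N} and \ref{lem:B}, we can choose $\delta$ so small that three quantities are at most $e^{\nu\tau_0}$ for all $\tau\in[\tau_0,0]$: the constant of $\cN-\tilde\cN$ in Lemma \ref{lem:N}, the norm of $B_{\bar\Theta}-\tilde B_{\bar\Theta}$, and the $L^q$ norm of $\tilde r=((K-\tilde K)*\bar\Theta)\cdot\nabla\bar\Theta$. From now on $\tau\in[\tau_0,0]$.

The rescaled particles $Z_\tau(x)=(\Phi_t(x)-X_t)/\ell$ satisfy
\begin{equation}\label{eq:Z}
\begin{gathered}
 \dd Z=(\tilde K*\Theta-y)(Z)\dd\tau+\sum_k\varsigma_k(\tau,Z)\dd\tilde W^k,\\
 \dd\big[\Theta(\tau,Z)\big]=\big[(a-\beta)\Theta+F\big](\tau,Z)\dd\tau .
\end{gathered}
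\end{equation}
Here $\dd\tilde W^k=\ell^{-a/2}\dd W^k$ are Brownian motions in the time $\tau$, and
\[
 \varsigma_k(\tau,y)=\ell^{a/2-1}\big[\sigma_k^\delta(X_t+\ell y)-\sigma_k^\ell(X_t)\big].
\]
In the deterministic case the last term is absent. By \eqref{eq:noise}, or by $c_\delta\le c_0$ in the deterministic case, the matrix $\Sigma=\sum_k\varsigma_k\otimes\varsigma_k$ obeys
\begin{equation}\label{eq:small}
 \operatorname{Tr}\Sigma(\tau,y)\le Ce^{2\nu\tau}\langle y\rangle^2.
\end{equation}
Since $\Phi_t$ preserves measure, $\int\phi\dd y=e^{-2\tau}\int\phi(Z_\tau(x))\dd x$ for integrable $\phi$. The identities in Steps 3 and 4 follow by applying It\^o's formula along \eqref{eq:Z} and integrating in $x$.

Define the continuous nondecreasing processes
\[
 \fm(\tau)=1+\sup_{\tau_0\le s\le\tau}e^{-\lambda s}\|w(s)\|_q,\qquad
 I(\tau)=\int_{\tau_0}^\tau e^{-(\lambda+\eps)s}|Y+V-cY_*|(s)\dd s.
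\]

\emph{Step 3: the Volterra equation.} Let $g(s)$ be a smooth deterministic path in $\cG$. Compute $\dd\langle\Theta,g\rangle$, subtract the steady equation for $\bar\Theta$, and use \eqref{eq:lin}. This gives
\begin{align*}
 \dd\langle w,g\rangle={}&\Big[\langle w,\partial_sg+\cA g\rangle+\sum_j(Y_j+V_j)\langle h_j,g\rangle+\cN(w,w;g)\Big]\dd s\\
 &+\Big[(\tilde\cN-\cN)(\Theta,\Theta;g)+\tfrac12\langle\Theta,\Sigma:D^2g\rangle\Big]\dd s+\sum_k\langle\Theta,\varsigma_k\cdot\nabla g\rangle\dd\tilde W^k.
\end{align*}
Fix $\tau$, and put $L=\lambda|\tau|/(2b_0)$ and $\tau'=\max(\tau_0,\tau-L)$. Take $g(s)=S(\tau-s)g_i$ and integrate over $[\tau',\tau]$. Let $R_i(\tau)$ be the integral of the second line. By \eqref{eq:bdd}, \eqref{eq:small}, It\^o's isometry and \eqref{eq:lambda},
\begin{equation}\label{eq:R}
 \E|R(\tau)|\le Ce^{b_0L+\nu\tau}\le Ce^{2\lambda\tau}.
\end{equation}
We obtain $Y(\tau)=\int_{\tau_0}^\tau\sM(\tau-s)(Y+V)(s)\dd s+E(\tau)$, where
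\begin{align*}
 E_i(\tau)={}&\langle w(\tau'),S(\tau-\tau')g_i\rangle-\int_{\tau_0}^{\tau'}\big[\sM(\tau-s)(Y+V)(s)\big]_i\dd s\\
 &+\int_{\tau'}^\tau\cN\big(w(s),w(s);S(\tau-s)g_i\big)\dd s+R_i(\tau).
\end{align*}
The first two terms vanish if $\tau'=\tau_0$. Otherwise they are at most $C\fm(\tau)e^{\lambda\tau-\kappa L}$, by Lemma \ref{lem:S} and \eqref{eq:M}. By Lemma \ref{lem:N}, the third term is at most $C\fm(\tau)^2e^{2\lambda\tau+b_0L}$. Since $-\kappa L=2\eps\tau$ and $b_0L=-\lambda\tau/2$,
\[
 |E(\tau)|\le C\fm(\tau)^2e^{(\lambda+2\eps)\tau}+|R(\tau)|.
\]
By \eqref{eq:Ystar} and the definition of $V$, the function $\tilde Y=Y+V-cY_*$ solves
\[
 \tilde Y(\tau)=\int_{\tau_0}^\tau\sM(\tau-s)\tilde Y(s)\dd s+E(\tau).
\]
The determinant $\cD$ has no zero in $\operatorname{Re}z\ge\lambda+\eps$. Lemma \ref{lem:PW}, applied to the kernel $e^{-(\lambda+\eps)s}\sM(s)$, therefore yields
\begin{equation}\label{eq:I}
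 I(\tau)\le C\fm(\tau)^2e^{\eps\tau}+C\int_{\tau_0}^0e^{-(\lambda+\eps)s}|R(s)|\dd s.
\end{equation}

\emph{Step 4: the $L^q$ estimate.} By \eqref{eq:Z} and the definition of $\bar F$,
\begin{align*}
 \dd\big[w(\tau,Z)\big]={}&\Big[(a-\beta)w+\tilde C_{\bar\Theta}w+\sum_jV_jh_j+\tilde r-\tfrac12\Sigma:D^2\bar\Theta\Big](Z)\dd\tau\\
 &-\sum_k(\varsigma_k\cdot\nabla\bar\Theta)(Z)\dd\tilde W^k.
\end{align*}
Let $\fh(w,\eta)=(\eta^2+w^2)^{q/2}-\eta^q$, which equals $w^2$ if $q=2$. By homogeneity, $w\partial_w\fh+\eta\partial_\eta\fh=q\fh$. Direct computation gives
\[
 |\partial_w\fh|\le q|w|^{q-1},\qquad|\partial^2_w\fh|\le q\eta^{q-2},\qquad\big||w|^q-\fh\big|+|\eta\partial_\eta\fh|\le C\eta^{q-1}|w|.
\]
Take $\eta=e^{\nu\tau}$ and $H(\tau)=\int\fh(w,\eta)\dd y$. Since $q(a-\beta)-2=-2q\kappa$, It\^o's formula gives
\begin{align*}
 \dd H={}&\Big[-2q\kappa H+\Big\langle\partial_w\fh,\ \tilde B_{\bar\Theta}w+\sum_jV_jh_j\Big\rangle\Big]\dd\tau+\dd N\\
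 &+\int\Big[(\nu-a+\beta)\eta\partial_\eta\fh+\partial_w\fh\,\big(\tilde r-\tfrac12\Sigma:D^2\bar\Theta\big)+\tfrac12\partial_w^2\fh\ \nabla\bar\Theta\cdot\Sigma\nabla\bar\Theta\Big]\dd y\dd\tau .
\end{align*}
Here $N$ is a martingale with $N_{\tau_0}=0$. By \eqref{eq:bdd} and \eqref{eq:small}, $\dd[N]\le Ce^{2\nu\tau}\dd\tau$, and the integral in the second line is $O(\eta^{q-1})$. Moreover,
\[
 \|\tilde B_{\bar\Theta}w\|_q\le\kappa\|w\|_q+C|Y|+C\eta.
\]
The resulting term $q\kappa\|w\|_q^q$ is absorbed by $-2q\kappa H$, up to $O(\eta^{q-1})$. Since $H(\tau_0)=0$, we get
\[
 \|w(\tau)\|_q^q\le C\int_{\tau_0}^\tau\|w\|_q^{q-1}(|Y|+|V|)\dd s+Ce^{(q-1)\nu\tau}+|N_\tau|.
\]
Now $|Y|+|V|\le|\tilde Y|+Ce^{\lambda s}$, so $\int_{\tau_0}^\tau(|Y|+|V|)\dd s\le Ce^{\lambda\tau}(1+I(\tau))$. Define
\[
 \Xi=1+\sup_{\tau_0\le\tau\le0}e^{-q\lambda\tau}|N_\tau|+\int_{\tau_0}^0e^{-(\lambda+\eps)s}|R(s)|\dd s.
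\]
By \eqref{eq:lambda}, $q\lambda\le(q-1)\nu/2$. Hence $\fm^q\le C\fm^{q-1}(1+I)+C\Xi$. Since $\fm\ge1$, it follows that
\begin{equation}\label{eq:m}
 \fm(\tau)\le C\big(I(\tau)+\Xi\big).
\end{equation}
Doob's inequality on unit intervals and \eqref{eq:R} show that $\E\,\Xi\le C$.

\emph{Step 5: conclusion.} By \eqref{eq:I} and \eqref{eq:m}, there is $C_1\ge1$ such that
\[
 \fm(\tau)\le C_1\Xi+C_1e^{\eps\tau}\fm(\tau)^2,\qquad\fm(\tau_0)=1.
\]
For $A\ge1$ define $\tau_A$ by $8C_1^2Ae^{\eps\tau_A}=1$, and let $\tau_0<\tau_A$. On the event $\{\Xi\le A\}$, the continuous process $\fm$ cannot take the value $2C_1A$ on $[\tau_0,\tau_A]$. So it stays below this value, and \eqref{eq:I} gives $I(\tau_A)\le CA$. On $[\tau_A,0]$ the integrand of $I$ is bounded by a constant depending only on $A$, by \eqref{eq:bdd}. Thus
\[
 \P\big(I(0)\le C_A\big)\ge1-C/A,
\]
with $C_A$ independent of $\tau_0$.

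Let $\tau_0\to-\infty$. Proposition \ref{prop:compact} gives a limit $\theta^c$, which is an equi-integrable $L^p$ solution. The joint law of $(W,f,X)$ is unchanged, so $X$ and $f$ are the same functionals of the limiting noise. For fixed $\tau_1<0$, the integral $\int_{\tau_1}^0e^{-(\lambda+\eps)\tau}|Y-cY_*|\dd\tau$ is a continuous function of $(\theta,X)$. Since $V\to0$ uniformly, the Portmanteau theorem shows that for $\theta^c$ this integral is at most $C_A+1$ with probability at least $1-C/A$. Letting $\tau_1\to-\infty$ and then $A\to\infty$ proves \eqref{eq:goal}.

The function $e^{-\lambda\tau}Y_*$ is periodic or constant, and it is not identically zero. Hence $\int_{-\infty}^0e^{-(\lambda+\eps)\tau}|Y_*|\dd\tau=\infty$. For different values of $c$, condition \eqref{eq:goal} therefore defines disjoint measurable sets of pairs $(\theta,W)$. This proves mutual singularity. Finally, apply Proposition \ref{prop:compact} jointly to the sequences that define $\theta^c$ and $\theta^{c'}$. This realises both solutions with the same noise and force, and by \eqref{eq:goal} they differ almost surely.
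\end{proof}

\appendix
\section{Auxiliary lemmas}\label{app}

\begin{lemma}\label{lem:mult}
Let $\mathfrak t(n,n')$ be smooth and supported in $\{|n|\lesssim M,\ |n'|\lesssim N\}$, with $|\nabla_n^i\nabla_{n'}^j\mathfrak t|\lesssim_{i,j}AM^{-i}N^{-j}$. If $1/r_1+1/r_2+1/r_3=1$, then
\[
 \Big|\iint\mathfrak t(n,n')\hat f_1(n)\hat f_2(n')\hat f_3(-n-n')\dd n\dd n'\Big|\lesssim A\|f_1\|_{r_1}\|f_2\|_{r_2}\|f_3\|_{r_3}.
\]
\end{lemma}

\begin{proof}
By rescaling and integration by parts, the Fourier transform of $\mathfrak t$ has $L^1$ norm $O(A)$. Up to a constant, the form is the integral of this transform against $\int f_1(x+y)f_2(x+y')f_3(x)\dd x$. Apply H\"older's inequality.
\end{proof}

The next statement is the half-line Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}.

\begin{lemma}\label{lem:PW}
Let $\sM\in L^1((0,\infty);\R^{J\times J})$ satisfy $\det(I-\widehat\sM(z))\ne0$ for $\operatorname{Re}z\ge0$. Then there is $\mathsf R\in L^1((0,\infty);\R^{J\times J})$ such that every locally integrable solution of the Volterra equation $Y=\sM*Y+E$ is given by $Y=E+\mathsf R*E$.
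\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:S}]
The field $b=K*\Theta-y$ satisfies $\operatorname{div}b=-2$ and $|\nabla^ib|\lesssim_i\langle y\rangle^{1-i}$. Its flow $\Psi_s$ therefore obeys $|g\circ\Psi_s|_j\le C_je^{C_js}|g|_j$. For $g\in\cG$, integration by parts gives
\[
 \langle\cA g,|g|^{q'-2}g\rangle=-2\kappa\|g\|_{q'}^{q'}+\langle(B_\Theta-\Pi)^*g,|g|^{q'-2}g\rangle\le-\kappa\|g\|_{q'}^{q'}.
\]
This proves uniqueness and the first bound.

For existence, replace $C_\Theta^*$ by $(C_\Theta^\delta)^*$. This operator and $\Pi^*$ have $C_c^\infty$ kernels, so Picard iteration along $\Psi_s$ gives a solution in $\cG$. The kernel $K^\delta$ is odd, and $|\nabla^iK^\delta|\lesssim_i|x|^{-1-\beta-i}$ with $\beta<2$. Hence, for $\phi$ supported in $\operatorname{supp}\Theta$, we have uniformly in $\delta$
\begin{equation}\label{eq:Kphi}
 \|K^\delta*\phi\|_{q'}\lesssim\|\phi\|_{W^{1,q'}},\qquad|K^\delta*\phi|_j\lesssim\|\phi\|_{C^{j+1}}\lesssim\|\phi\|_{W^{j+3,q'}}.
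\end{equation}
Apply a derivative $\partial^j$ of order $j$ to the equation. The result is $\partial_s\partial^jg=b\cdot\nabla\partial^jg+(C^\delta_\Theta)^*\partial^jg$, up to terms whose $L^{q'}$ norm is at most $C_j\|g\|_{W^{j,q'}}$; here we use the first bound in \eqref{eq:Kphi}. In the $L^{q'}$ estimate, $(C_\Theta^\delta)^*$ may be replaced by $(B_\Theta^\delta)^*$, which is uniformly bounded. Therefore $\|g(s)\|_{W^{j,q'}}\le C_je^{C_js}\|g(0)\|_{W^{j,q'}}$, uniformly in $\delta$.

The second bound in \eqref{eq:Kphi} and Duhamel's formula along $\Psi_s$ now give the estimate for $|g(s)|_j$, uniformly in $\delta$. The Ascoli--Arzel\`a theorem lets us pass to the limit $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

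\bibitem{BG} M. Bagnara, L. Galeati, \emph{Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise}, arXiv:2601.05982.

\bibitem{BGM} M. Bagnara, L. Galeati, M. Maurelli, \emph{Regularization by rough Kraichnan noise for the generalised SQG equations}, arXiv:2405.12181.

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.

\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{CM} M. Coghi, M. Maurelli, \emph{Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity}, arXiv:2308.03216.

\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.

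\bibitem{DGT} A. Debussche, N. Glatt-Holtz, R. Temam, \emph{Local martingale and pathwise solutions for an abstract fluids model}, Phys. D 240 (2011), 1123--1144.

\bibitem{DM} M. Dolce, G. Mescolini, \emph{Self-similar instability and forced nonuniqueness: an application to the 2D Euler equations}, arXiv:2411.18452.

\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, \emph{Nonlinear instability in an ideal fluid}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 187--209.

\bibitem{GGM} L. Galeati, F. Grotto, M. Maurelli, \emph{Anomalous regularization in Kraichnan's passive scalar model}, arXiv:2407.16668.

\bibitem{GLP} L. Galeati, E. Luongo, U. Pappalettera, \emph{Anomalous properties of 2D active scalars perturbed by rough transport noise}, arXiv:2609.25897.

\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.

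\bibitem{GK} I. Gy\"ongy, N. Krylov, \emph{Existence of strong solutions for It\^o's stochastic equations via approximations}, Probab. Theory Related Fields 105 (1996), 143--158.

\bibitem{HZZ} M. Hofmanov\'a, R. Zhu, X. Zhu, \emph{Non-uniqueness of Leray--Hopf solutions for stochastic forced Navier--Stokes equations}, arXiv:2309.03668.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{JL1} S. Jiao, D. Luo, \emph{Well-posedness of stochastic mSQG equations with Kraichnan noise and $L^p$ data}, arXiv:2405.01045.

\bibitem{JL2} S. Jiao, D. Luo, \emph{On the pathwise uniqueness of stochastic 2D Euler equations with Kraichnan noise and $L^p$-data}, arXiv:2406.07167.

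\bibitem{Kun} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LT} D. Luo, B. Tang, \emph{Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus}, arXiv:2611.12003.

\bibitem{MP} C. Marchioro, M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. 154 (1993), 49--61.

\bibitem{MS} F. Mengual, M. Solera, \emph{Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations}, arXiv:2601.00331.

\bibitem{Sch} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995), 1077--1104.

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.

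\end{thebibliography}

\end{document}
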